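# Hörmander's Condition and Unique Ergodicity for Semilinear SPDEs: the Sharp Stability Hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hairer and Mattingly proved that a parabolic SPDE with polynomial nonlinearity and additive noise is asymptotically strong Feller if it satisfies Hörmander's condition, has an exponential Lyapunov function, and has a Jacobian with moments of all orders. We determine how much of this stability hypothesis is needed.

For any smooth nonlinearity, it suffices that the brackets be dense on one accessible open set and that, almost surely, the *logarithm* of the norm of the Jacobian have bounded time averages, under mild pathwise growth and recurrence conditions. No Lyapunov function and no bound on the Malliavin matrix is used.

The logarithm is optimal. For every $\varphi(t)=o(t)$ we construct an irreducible cubic equation, driven by one Brownian motion and satisfying Hörmander's condition everywhere, with two ergodic invariant measures under which $\varphi(\log^+\|J\|)$ is integrable. In particular, the bracket condition alone does not imply the asymptotic strong Feller property.

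## 1 Introduction

For a finite-dimensional diffusion, Hörmander's bracket condition forces distinct ergodic invariant measures to have disjoint supports. No moment condition is involved. This article asks what remains of that statement for parabolic equations
$$
du=F(u)\,dt+G\,dW,\qquad F(u)=-Lu+N(u),\qquad Gw=\sum_{j=1}^d g_jw_j, \tag{1.1}
$$
in a separable Hilbert space $H$, where $W$ is a $d$-dimensional Wiener process. We write $P_t$ for the Markov semigroup and $J_{s,t}$ for the derivative of $u_t$ with respect to $u_s$.

The basic result is [HM11, Theorem 8.1]. Let $N$ be a polynomial whose leading part is the symmetric $m$-linear map $N_m$. Suppose that the *constant brackets*, obtained from the $g_j$ by repeatedly applying $N_m$, span a dense subspace. Then $P_t$ is asymptotically strong Feller, provided that there are a coercive function $V$ and $\eta<1$ with
$$
\mathbf E e^{V(u_1)}\le Ce^{\eta V(u_0)},\qquad
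\mathbf E\sup_{0\le s\le t\le1}\big(\|u_t\|^p+\|J_{s,t}\|^p\big)\le C_{p,\delta}\,e^{\delta V(u_0)} \tag{1.2}
$$
for all $p,\delta>0$, and that a similar bound holds for the second variation. We show that (1.2) can be replaced by a logarithmic, purely pathwise condition, and that the logarithm cannot be weakened.

### 1.1 Main results

The following is assumed throughout.

**Assumption A.**

1. $L$ is selfadjoint and strictly positive, with compact resolvent. We write $H_\gamma$, $\gamma\in\mathbb R$, for the scale with norms $\|L^\gamma\cdot\|$, and $H_\infty=\bigcap_\gamma H_\gamma$.
2. For some $a\in[0,1)$ and every $\gamma\ge0$, the map $N\colon H_\gamma\to H_{\gamma-a}$ is smooth, and $N$ and each of its derivatives are bounded on bounded sets. The $g_j$ belong to $H_\infty$.
3. For every initial condition, the mild solution is almost surely global.

By a vector field we mean a map $Q\colon H_\infty\to H_\infty$ which, for every $r$, extends smoothly from some $H_s$ to $H_r$. These form a Lie algebra under $[P,Q]=DQ\,P-DP\,Q$. Let $\mathfrak L$ be the smallest linear space of vector fields that contains the $g_j$ and is stable under bracketing with $F$ and with the $g_j$. We say that *Hörmander's condition holds on* $O\subset H$ if $\{Q(z):Q\in\mathfrak L\}$ is dense in $H$ for every $z\in O\cap H_\infty$. By the Jacobi identity, $\mathfrak L$ is stable under bracketing with its own elements. It therefore contains the constant brackets when $N$ is a polynomial of degree $m\ge2$.

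An open set $O$ is *accessible* if for every $z\in H$ there is $t>0$ with $P_t(z,O)>0$. A point is accessible if all its open neighbourhoods are. Set
$$
K_k=\sup_{k\le s\le t\le k+1}\|J_{s,t}\|\ge1,\qquad R_k=\sup_{k\le t\le k+1}\|u_t\|,
$$
$$
\Theta(r)=1+r+\sup_{\|z\|\le r+1}\big(\|DN(z)\|+\|D^2N(z)\|\big),
$$
where $N$ is viewed as a map from $H$ to $H_{-a}$.

**Definition 1.1.** A point $z$ is *tame* if the solution starting from $z$ almost surely satisfies:

- **(T1)** $\sum_{k<n}\log K_k=O(n)$;
- **(T2)** $\log\Theta(R_n)=O(n)$;
- **(T3)** for some $R<\infty$, the set $\{k:R_k\le R\}$ has positive lower density.

The number $R$ and the implied constants may be random, with no integrability. For polynomial $N$, (T2) says only that the solution grows at most exponentially. All three conditions follow from
$$
\sum_{k<n}X_k=O(n),\qquad X_k=\log K_k+\log\Theta(R_k). \tag{1.3}
$$

**Theorem 1.2.** *Suppose that Hörmander's condition holds on an accessible open set, and let $z$ be tame. For all $\varepsilon,\zeta>0$ there exist $r,C>0$ such that, whenever $\|z'-z\|\le r$, the solutions $u,u'$ starting from $z,z'$ can be coupled so that*
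$$
\mathbf P\big(\|u_t-u_t'\|\le Ce^{-\zeta t}\|z-z'\|\ \text{ for all }t\ge0\big)\ge1-\varepsilon. \tag{1.4}
$$
*In particular, $P_t$ is asymptotically strong Feller at $z$.*

**Corollary 1.3.** *Suppose that Hörmander's condition holds on an accessible open set.*

1. *A tame point belongs to the support of at most one ergodic invariant probability measure.*
2. *If some accessible point is tame, there is exactly one invariant probability measure $\mu$. From every initial condition for which (T3) holds almost surely, $T^{-1}\int_0^T\delta_{u_t}dt\to\mu$ weakly, almost surely.*
3. *If every point is accessible, an invariant probability measure $\mu$ with $\mathbf E_\mu X_0<\infty$ is the only invariant probability measure.*

One might hope to drop (T1), at least for irreducible polynomial equations. The second main result rules this out.

**Theorem 1.4.** *Let $\varphi\colon\mathbb R_+\to\mathbb R_+$ be nondecreasing, with $\varphi(t)=o(t)$ as $t\to\infty$. There is an equation satisfying Assumption A, with $d=1$, $a=0$ and $N$ a polynomial of degree three, such that:*

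1. *the constant brackets span a dense subspace of $H$;*
2. *every point is accessible;*
3. *there are two distinct ergodic invariant probability measures $\mu_1,\mu_2$, and*
$$
\mathbf E_{\mu_i}\big[\varphi(\log K_0)+\log\Theta(R_0)+\varphi(\|u_0\|^2)\big]<\infty,\qquad i=1,2. \tag{1.5}
$$

*Both measures have full support, and $P_t$ is asymptotically strong Feller at no point.*

**Remark 1.5.** By Birkhoff's theorem, $\mu_i$-almost every point satisfies (T2), (T3) and $\sum_{k<n}\varphi(\log K_k)=O(n)$. Thus Theorem 1.2 and all three parts of Corollary 1.3 become false if $\log K_k$ is replaced by any sublinear function of it.

The threshold is also sharp in terms of $\mu$ alone. For a cubic equation with $a=0$ and properties 1 and 2, one invariant measure with finite second moment forces uniqueness (Section 7.2). By (1.5), moments of all orders $p<2$ do not.

### 1.2 Relation to earlier work

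The bounds (1.2) make every point tame (Section 7.1). In addition to weakening them, Theorem 1.2 drops the polynomial structure, allows all brackets without a quantitative lower bound, and requires them only locally. Gerasimovičs and Hairer [GH19] extended the Malliavin estimates of [HM11] to multiplicative noise, still assuming moments of all orders for the solution and its Jacobian.

The mechanism behind Theorem 1.2 is that a control operator with dense range can almost cancel a compact Jacobian. This idea is not new. Kuksin, Nersesyan and Shirikyan [KNS20] used it for bounded noise. Lian, Liu and Lu [LLL26a] combined it with a negative stationary logarithmic mean and Ramer's theorem, in their study of the projective Navier–Stokes process.

The closest general results are the mixing criteria of Liu and Lu [LL26] and of Liu, Lu and Shi [LLS26], which also cover non-parabolic equations. The latter has the weaker moment assumptions. It requires a Lyapunov function with all polynomial moments, all moments of the logarithmic amplification, dense Malliavin range from every initial condition, and uniform irreducibility. Theorem 1.2 needs only almost sure bounds along the solution from one point, which need not be typical for any invariant measure. Lin, Liu and Lu [LLL26b] allow fractional logarithmic moments in exchange for quantitative control of the Malliavin operator. Theorem 1.4 shows that some additional input is unavoidable below the first logarithmic moment. We know of no earlier counterexample of this kind.

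Stronger hypotheses do give conclusions that we do not recover: the gradient bound and smooth densities of [HM11], and the mixing rates of [LL26, LLS26, LLL26b].

### 1.3 Ideas of the proofs and plan of the article

During a unit time interval in which the solution visits the set where the brackets are dense, a shift of the noise can shrink a small perturbation by any prescribed factor $\delta$. We show that finitely many shift operators achieve this at a frequency *independent of $\delta$*. Condition (T1) bounds the growth during the other intervals, so a small $\delta$ wins. The choice of operator anticipates the noise. By making this choice at random, we can estimate its cost with the Cameron–Martin formula alone.

In the counterexample, rare bursts make each of infinitely many modes $y_k$ unstable on average, while $y_{k+1}$ inhibits $y_k$. Either the even modes or the odd modes can then be the active ones. The choice acts as a boundary condition at $k=\infty$, which the noise never erases. Storing information on a hierarchy of time scales is inspired by the non-unique $g$-measures of Bramson and Kalikow [BK93].

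Section 2 deduces Corollary 1.3, and Section 3 collects analytic preliminaries. Section 4 proves Theorem 1.2, using a result on the Malliavin matrix proved in Section 5. Section 6, which can be read independently, proves Theorem 1.4. Section 7 verifies tameness in examples.

## 2 Ergodic consequences

*Proof of Corollary 1.3.* For an ergodic $\mu$, let $h_\mu(z)$ be the probability that the empirical measures of the solution from $z$ converge to $\mu$. Two paths whose distance tends to zero either both have this property or both lack it. By (1.4), $h_\mu$ is therefore continuous at every tame point. Since $h_\mu=1$ $\mu$-almost everywhere, $h_\mu(z)=1$ for every tame $z\in\operatorname{supp}\mu$. This proves part 1.

Let $z_*$ be accessible and tame. It lies in the support of every invariant measure, so part 1 and ergodic decomposition give uniqueness.

For existence we follow Lasota and Szarek [LS06]. Suppose that $\{P_t(z_*,\cdot)\}_{t\ge0}$ is not tight. Since $H$ is complete, we can find $\varepsilon>0$, times $t_i$, and infinitely many compact sets $C_i$ at mutual distance at least $\varepsilon$, with $P_{t_i}(z_*,C_i)\ge\varepsilon$. Let $C_i'$ be their $\varepsilon/3$-neighbourhoods. By (1.4), there is an open ball $U$ around $z_*$ such that $P_{t_i}(z,C_i')\ge\varepsilon/2$ for all $z\in U$ and all $i$. Lemma 3.2 below, Fatou's lemma and the Markov property give
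$$
\beta:=\liminf_{T\to\infty}\frac1T\int_0^TP_t(z_*,U)\,dt>0 .
$$
Each of the disjoint sets $C_i'$ then has lower Cesàro mass at least $\beta\varepsilon/2$, which is impossible. The family is therefore tight, and the Krylov–Bogolyubov theorem yields an invariant measure $\mu$.

Let $z$ satisfy (T3). By Lemma 3.2 and the conditional Borel–Cantelli lemma, the solution from $z$ almost surely hits every ball around $z_*$. Since $h_\mu$ tends to $1$ at $z_*$, the strong Markov property gives $h_\mu(z)=1$. This proves part 2.

In part 3, Birkhoff's theorem gives (1.3) from $\mu$-almost every point, so part 2 applies. ∎

## 3 Analytic setting

Let $\mathcal W$ be the space of continuous paths $w\colon[0,1]\to\mathbb R^d$ with $w_0=0$. We write $\mathbb W$ for Wiener measure, $\mathcal C\subset\mathcal W$ for the Cameron–Martin space, and $W^k=W_{k+\cdot}-W_k\in\mathcal W$. Let $\mathcal D\subset H\times\mathcal W$ be the set of $(z,w)$ for which the solution $u_t=\Phi_t(z,w)$ exists on $[0,1]$.

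We use the following standard facts. They follow from the Picard iteration, the implicit function theorem and parabolic bootstrapping, as in [HM11, Sections 3 and 4.1]; polynomial structure plays no role in them.

- **(F1)** $\mathcal D$ is open and $\Phi\colon\mathcal D\to C([0,1],H)$ is $C^1$. Its derivative in $z$ is $J_{0,t}$. Its derivative in the direction $h\in\mathcal C$ is $\mathcal A_th=\int_0^tJ_{s,t}G\dot h_s\,ds$. In particular, $P_t$ is Feller.
- **(F2)** $J_{s,t}$ is strongly continuous in $(s,t)$, and compact for $s<t$. For $\theta<1-a$, the $H_\theta$-norm of $u_1$ is bounded in terms of $R_0$ and $\|w\|_\infty$.
- **(F3)** On $(0,1]$, the path $v=u-Gw$ is $C^1$ in every $H_\gamma$, with $\dot v=F(u)$.

The first lemma estimates the range of validity of the linearisation.

**Lemma 3.1.** *There is $c>0$ such that, if $(z,w)\in\mathcal D$ and*
$$
\|\rho\|\le cK_0^{-2}\,\Theta(R_0)^{-1/(1-a)},
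$$
*then $(z+\rho,w)\in\mathcal D$ and $\sup_t\|\Phi_t(z+\rho,w)-\Phi_t(z,w)\|\le2K_0\|\rho\|$.*

*Proof.* Write $K=K_0$ and $\Theta=\Theta(R_0)$, and let $\rho_t$ be the difference of the two solutions. Choose an integer $m\le C\Theta^{1/(1-a)}$ with
$$
\Theta\int_0^{1/m}\|e^{-Ls}\|_{H_{-a}\to H}\,ds\le\tfrac12,
$$
and put $t_j=j/m$.

Suppose that $\|\rho_{t_j}\|\le1/4$. The mild formulation and a continuity argument show that $\rho_t$ exists on $[t_j,t_{j+1}]$, with $\|\rho_t\|\le2\|\rho_{t_j}\|$. On this interval $e_t=\rho_t-J_{t_j,t}\rho_{t_j}$ satisfies, by Taylor's formula,
$$
\sup\|e_t\|\le\tfrac12\sup\|e_t\|+\tfrac14\sup\|\rho_t\|^2 ,
$$
so $\|e_t\|\le2\|\rho_{t_j}\|^2$. Propagating these errors with $J$ gives
$$
\|\rho_t\|\le K\|\rho\|+2mK\max_{i\le j}\|\rho_{t_i}\|^2,\qquad t\in[t_j,t_{j+1}],
$$
as long as $\|\rho_{t_i}\|\le 1/4$ for all $i\le j$. If $\|\rho\|\le1/(8mK^2)$, induction on $j$ yields $\|\rho_t\|\le2K\|\rho\|\le1/4$ throughout. ∎

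**Lemma 3.2.**

1. *If (T3) holds almost surely from $z$, then for every $\varepsilon>0$ there are a compact set $\mathcal K$ and $\beta_0>0$ such that, with probability at least $1-\varepsilon$, the set $\{k:u_k\in\mathcal K\}$ has lower density at least $\beta_0$.*
2. *If $\mathcal K$ is compact and $U$ is open and accessible, there is an integer $T$ with $\int_0^TP_t(z,U)\,dt>1/T$ for all $z\in\mathcal K$.*

*Proof.* Choose deterministic $R,\beta_0$ such that $\{k:R_k\le R\}$ has lower density at least $2\beta_0$ with probability at least $1-\varepsilon$. Choose $R'$ with $\mathbb W(\|w\|_\infty>R')\le\beta_0$. By (F2), $u_{k+1}$ lies in a fixed compact set whenever $R_k\le R$ and $\|W^k\|_\infty\le R'$. The law of large numbers gives part 1.

The function $P_t(z,U)$ is lower semicontinuous in each variable. Hence the sets of $z$ satisfying the inequality in part 2 are open, increase with $T$, and cover $H$. One of them contains $\mathcal K$. ∎

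## 4 Smoothing by a randomised shift

Let $O$ be the accessible open set of Theorem 1.2. Proposition 5.1 below provides a set $\mathcal W_0$ of full Wiener measure such that $\mathcal A_t$ has dense range whenever $w\in\mathcal W_0$, $t>0$ and $\Phi_t(z,w)\in O$. This is the only use of the bracket condition.

### 4.1 Choosing the shifts

**Definition 4.1.** A *$\delta$-rule* consists of bounded operators $B_1,\dots,B_m\colon H\to\mathcal C$, Lipschitz functions $\chi_i\ge0$ on $H\times\mathcal W$ with $\chi:=\sum_{i=1}^m\chi_i\le1$, and constants $r_*,C_*>0$, with the following property. If $\chi_i(z,w)>0$ and $\|\rho\|\le r_*$, then
$$
\Delta_t=\Phi_t(z+\rho,w+B_i\rho)-\Phi_t(z,w)
$$
is defined on $[0,1]$, with $\|\Delta_1\|\le\delta\|\rho\|$ and $\sup_t\|\Delta_t\|\le C_*\|\rho\|$.

**Lemma 4.2.** *Let (T3) hold almost surely from $z$, and let $\varepsilon>0$. There is $\beta>0$ such that, for every $\delta\in(0,1)$, some $\delta$-rule satisfies*
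$$
\mathbf P_z\Big(\liminf_{n\to\infty}\frac1n\sum_{k<n}\chi(u_k,W^k)\ge\beta\Big)\ge1-\varepsilon .
$$

*Proof.* Let $\mathcal G$ be the set of $(y,w)\in\mathcal D$ such that $w\in\mathcal W_0$ and $\Phi_t(y,w)\in O$ for some $t\in(0,1]$. Fix a point of $\mathcal G$ and such a $t$.

Approximate the compact operator $J_{0,t}$ by one of finite rank, and approximate a basis of the range of the latter by elements of the range of $\mathcal A_t$. This gives $B\colon H\to\mathcal C$ with $\|J_{0,t}+\mathcal A_tB\|$ as small as we like. We may take the paths $B\rho$ to be constant on $[t,1]$, so that
$$
\|J_{0,1}+\mathcal A_1B\|=\|J_{t,1}(J_{0,t}+\mathcal A_tB)\|<\delta .
$$
By (F1) and the mean value inequality, the estimates of Definition 4.1 hold with this $B$ on an open ball around the point, for some $r_*,C_*$.

Countably many such balls $V_i$, with operators $B_i$, cover $\mathcal G$. For $i\le m$ put
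$$
\psi_i=1\wedge m\operatorname{dist}(\cdot,V_i^c),\qquad \chi_i=\max_{j\le i}\psi_j-\max_{j<i}\psi_j,
$$
the empty maximum being zero. This defines a $\delta$-rule for each $m$. The corresponding sums $\chi^{(m)}$ increase with $m$, and tend to $1$ on $\mathcal G$.

Take $\mathcal K,\beta_0,T$ from Lemma 3.2 with $U=O$. They do not depend on $\delta$. The functions
$$
f_m(y)=\mathbf E_y\sum_{j<T}\chi^{(m)}(u_j,W^j)
$$
are continuous, and increase to a limit that is at least $\int_0^TP_t(y,O)\,dt$. By compactness, $f_m>1/T$ on $\mathcal K$ for some $m$. Fix this $m$ and write $\chi=\chi^{(m)}$.

Along each residue class of $k$ modulo $T$, the variables $\sum_{j<T}\chi(u_{k+j},W^{k+j})-f_m(u_k)$ are bounded martingale differences. Almost surely, therefore,
$$
T\sum_{k<n}\chi(u_k,W^k)\ge\sum_{k<n}f_m(u_k)-o(n)\ge\frac1T\#\{k<n:u_k\in\mathcal K\}-o(n).
$$
The claim follows with $\beta=\beta_0/T^2$. ∎

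### 4.2 The cost of one step

Given a rule, put $\chi_0=1-\chi$ and $B_0=0$.

**Lemma 4.3.** *For every rule there is a constant $C_1$ with the following property. For $y,\rho\in H$ there is a random triple $(w,i,w')$, with law measurable in $(y,\rho)$, such that $w$ and $w'$ both have law $\mathbb W$, and*
$$
\mathbf P(i=j\mid w)=\chi_j(y,w),\qquad \mathbf P(w'\ne w+B_i\rho)\le C_1\|\rho\| .
$$

*Proof.* Sample $w$ and $i$ as prescribed, and put $h_j=B_j\rho$ and $\tilde w=w+h_i$. Let $\mathcal E_h$ be a jointly measurable version of the Cameron–Martin density of $\mathbb W$ translated by $h$. The law of $\tilde w$ has density
$$
p(w)=\sum_{j=0}^m\chi_j(y,w-h_j)\,\mathcal E_{h_j}(w).
$$
Since $\sum_{j=0}^m\chi_j=1$ and $\int|\mathcal E_h-1|\,d\mathbb W\le\|h\|_{\mathcal C}$, we have
$$
\int|p-1|\,d\mathbb W\le\sum_{j=1}^m\big(\|h_j\|_{\mathcal C}+\operatorname{Lip}(\chi_j)\|h_j\|_\infty\big)\le C_1\|\rho\| .
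$$
Set $w'=\tilde w$ with probability $1\wedge p(\tilde w)^{-1}$. Otherwise, draw $w'$ from the normalisation of $(1-p)_+\mathbb W$. Then $w'$ has density $p\wedge1+(1-p)_+=1$, and the second case has probability at most $C_1\|\rho\|$. ∎

### 4.3 Proof of Theorem 1.2

We prove (1.4) with $4\varepsilon$ in place of $\varepsilon$. Let $r_n=cK_n^{-2}\Theta(R_n)^{-1/(1-a)}$. By (T1) and (T2), there is $\Lambda>0$ such that, with probability at least $1-\varepsilon$,
$$
\sum_{k\le n}\log(2K_k)\le\Lambda(n+1),\qquad r_n\ge e^{-\Lambda(n+1)}\qquad\text{for all }n\ge0. \tag{4.1}
$$
Take $\beta$ from Lemma 4.2, define $\delta$ by $\delta^{\beta/2}=e^{-2\Lambda-\zeta}$, and fix the $\delta$-rule given by that lemma.

We construct the coupling one step at a time. Given the past, put $\rho_k=u_k'-u_k$ and sample $(W^k,i_k,W'^k)$ by Lemma 4.3 with $(y,\rho)=(u_k,\rho_k)$. Drive $u$ by $W^k$ and $u'$ by $W'^k$. Conditionally on the past, each of these blocks has law $\mathbb W$, so both processes solve (1.1). Say that step $k$ *fails* if $W'^k\ne W^k+B_{i_k}\rho_k$.

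The law of $(u,W,(i_k))$ does not depend on $z'$. The variables $\mathbf 1_{i_k\ne0}-\chi(u_k,W^k)$ are bounded martingale differences. By Lemma 4.2 there is thus $n_0$, independent of $z'$, such that with probability at least $1-2\varepsilon$,
$$
\#\{k<n:i_k\ne0\}\ge\beta n/2-n_0\qquad\text{for all }n\ge0. \tag{4.2}
$$

Put $b_n=\delta^{-n_0}e^{-(\Lambda+\zeta)n}\|\rho_0\|$. For $\|\rho_0\|$ small enough,
$$
b_0\le r_*\wedge e^{-\Lambda},\qquad C_1\sum_nb_n\le\varepsilon .
$$
By Lemma 4.3, the probability that some step $n$ fails while $\|\rho_n\|\le b_n$ is then at most $\varepsilon$. We work on the event, of probability at least $1-4\varepsilon$, on which this does not happen and (4.1) and (4.2) hold.

We claim that $\|\rho_n\|\le b_n$ for all $n$. Suppose that this is true for all indices $k<n$. Then none of these steps fails, and $\|\rho_k\|\le r_*\wedge r_k$. Step $k$ multiplies the distance by at most $\delta$ if $i_k\ne0$, and by at most $2K_k$ otherwise, by Lemma 3.1. Hence
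$$
\|\rho_n\|\le e^{\Lambda n}\delta^{\beta n/2-n_0}\|\rho_0\|=b_n ,
$$
which proves the claim. For $t\in[n,n+1]$ it follows that
$$
\|u_t-u_t'\|\le\big(C_*\vee e^{\Lambda(n+1)}\big)b_n\le Ce^{-\zeta t}\|\rho_0\| .
$$

Finally, let $d_n(y,y')=1\wedge n\|y-y'\|$, and use the same symbol for the associated Wasserstein distance. By (1.4),
$$
\lim_{r\to0}\ \limsup_{n\to\infty}\ \sup_{\|z'-z\|\le r}d_n\big(P_n(z,\cdot),P_n(z',\cdot)\big)=0 .
$$
This is the asymptotic strong Feller property at $z$, as defined in [HM06]. ∎

## 5 The range of the Malliavin matrix

The Malliavin matrix $\mathcal A_T\mathcal A_T^*$ and the operator $\mathcal A_T$ have ranges with the same closure. As in [MP06, HM11, GH19], we identify brackets in this closure by playing the roughness of $W$ against the regularity of the other terms. Since no estimate is required, a simple form of the "true roughness" of [FS13] is enough.

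Let $\mathcal W_0$ be the set of $w$ such that, for every rational $s\in(0,1)$, every $e\in\mathbb Q^d$ is a limit point of $(w_t-w_s)/\sqrt{t-s}$ as $t\downarrow s$. By scaling, the events
$$
\{|2^{n/2}(w_{s+2^{-n}}-w_s)-e|<\varepsilon\}
$$
have a positive probability independent of $n$. By Blumenthal's zero-one law they occur infinitely often almost surely. Thus $\mathbb W(\mathcal W_0)=1$.

**Proposition 5.1.** *If $(z,w)\in\mathcal D$, $w\in\mathcal W_0$ and $T\in(0,1]$, then the closure of the range of $\mathcal A_T$ contains $Q(u_T)$ for every $Q\in\mathfrak L$.*

*Proof.* Let $\psi$ be orthogonal to the range. For a vector field $Q$, set
$$
f_Q(s,\xi)=\langle\psi,J_{s,T}\,Q(v_s+G\xi)\rangle,\qquad s\in(0,T),\ \xi\in\mathbb R^d .
$$
Duhamel's formula, applied to the constant path $q\in H_1$, gives
$$
J_{s,T}q=q+\int_s^TJ_{r,T}DF(u_r)q\,dr .
$$
Together with (F3), this shows that $f_Q$ is jointly $C^1$ and smooth in $\xi$, and that at $\xi=w_s$,
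$$
\partial_{\xi_j}f_Q=f_{[g_j,Q]},\qquad \partial_sf_Q=f_{[F,Q]}. \tag{5.1}
$$

Let $\mathfrak N$ be the linear space of those $Q$ with $f_Q(s,w_s)=0$ for all $s\in(0,T)$. It contains the $g_j$, by the choice of $\psi$. Let $Q\in\mathfrak N$ and let $s$ be rational. As $t\downarrow s$,
$$
0=\partial_sf_Q(s,w_s)(t-s)+\nabla_\xi f_Q(s,w_s)\cdot(w_t-w_s)+O(|w_t-w_s|^2)+o(t-s).
$$
Divide by $\sqrt{t-s}$ and take a sequence along which $(w_t-w_s)/\sqrt{t-s}\to e$. Since $e\in\mathbb Q^d$ is arbitrary, $\nabla_\xi f_Q(s,w_s)=0$. Now take a sequence corresponding to $e=0$ and divide by $t-s$. This gives $\partial_sf_Q(s,w_s)=0$.

By (5.1) and continuity in $s$, both $[g_j,Q]$ and $[F,Q]$ belong to $\mathfrak N$. Hence $\mathfrak L\subset\mathfrak N$. Letting $s\uparrow T$ gives $\langle\psi,Q(u_T)\rangle=0$ for all $Q\in\mathfrak L$. ∎

## 6 A cubic equation with two invariant measures

This section proves Theorem 1.4. Up to an additive constant, $\varphi$ is dominated by a continuous, concave, increasing function which is $o(t)$, vanishes at $0$, and is at least $\sqrt t$. We assume that $\varphi$ itself has these properties. In particular, it is subadditive.

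### 6.1 The equation

Let $H=\ell^2\oplus\ell^2$, with coordinates $(x_n)_{n\ge0}$, $(y_k)_{k\ge1}$ and basis vectors $e_n,e_k'$. Put $\lambda_0=1$ and $\lambda_n=n+10$ for $n\ge1$. Consider
$$
\begin{aligned}
dx_0&=-x_0\,dt+dW,\\
\dot x_n&=-\lambda_nx_n+\kappa_nx_0^2x_{n-1},&&n\ge1,\\
\dot y_k&=(\alpha_k-\lambda_k-y_{k+1}^2-y_k^2)\,y_k+f_k,&&k\ge1,
\end{aligned} \tag{6.1}
$$
where
$$
\alpha_k=\sum_{n_{k-1}<n\le n_k}x_n^2,\qquad f_k=\varepsilon_k+\eta_kx_0x_k^2 .
$$
The integers $0=n_0<n_1<\cdots$ and the constants $\kappa_n\in(0,20]$, $\varepsilon_k\in(0,2^{-k}]$ and $\eta_k\in(0,1]$ will be chosen later.

**Lemma 6.1.** *For any such choice, (6.1) satisfies Assumption A with $a=0$, as well as properties 1 and 2 of Theorem 1.4. Moreover,*
$$
\log K_0\le C\int_0^1(1+\|u_t\|^2)\,dt,\qquad
\log\Theta(R_0)\le C\Big(1+\log(1+\|u_0\|)+\sup_{[0,1]}|x_0|^3\Big). \tag{6.2}
$$

*Proof.* Let $Le_n=\lambda_ne_n$ and $Le_k'=\lambda_ke_k'$. Since $\lambda_{n+1}/\lambda_n$ is bounded and $\alpha_k\le\|x\|^2$, the remaining terms define a continuous cubic polynomial $N$ on every $H_\gamma$, $\gamma\ge0$. Gronwall's lemma gives the first bound in (6.2). With $\bar x=(x_n)_{n\ge1}$, we have
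$$
\frac d{dt}\|\bar x\|\le20x_0^2\big(\|\bar x\|+|x_0|\big),\qquad
\frac d{dt}\|y\|^2\le\sum_k\big(\tfrac12\alpha_k^2+f_k^2\big)\le C(1+\|x\|)^6 .
$$
This gives global existence and the second bound.

For $n\ge0$, the vector $N_3(e_0,e_0,e_n)$ is a nonzero multiple of $e_{n+1}$. For $k\ge1$, the vector $N_3(e_0,e_k,e_k)$ is a nonzero multiple of $e_k'$. This is property 1.

For property 2 we use the classical saturation argument [JK85, GHM18]. Write $z\rightsquigarrow z'$ if continuous driving paths steer $z$ into every neighbourhood of $z'$. This relation is transitive, and closed in $z'$. Since Wiener measure has full support, it suffices to prove that it always holds.

Let $E$ be the linear space of those $h\in H_\infty$ such that $z\rightsquigarrow z+th$ for all $z\in H$ and $t\in\mathbb R$. Steep linear driving paths show that $e_0\in E$. Given $h\in E$, let $u$ solve the equation with $W=0$ and $u_0=z+\tau^{-1/3}h$. Then $p_s=u_{\tau s}-\tau^{-1/3}h$ satisfies $z\rightsquigarrow p_1$ and
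$$
\dot p=-\tau Lp-\tau^{2/3}Lh+\tau N(p+\tau^{-1/3}h),\qquad p_0=z .
$$
As $\tau\to0$, the last term converges to $N_3(h,h,h)$ uniformly on bounded sets. The mild formulation therefore gives $p_1\to z+N_3(h,h,h)$. Replacing $h$ by $t^{1/3}h$ shows that $N_3(h,h,h)\in E$. By polarisation, $E$ contains all constant brackets, so it is dense. ∎

### 6.2 Rare bursts

Let $W$ be a two-sided Brownian motion. We call a process *stationary* if it is continuous, is adapted to the increments of $W$, and commutes with the time shift of these increments. This shift is ergodic. Expectations of stationary processes are taken at time $0$.

Let $\xi_0$ be the stationary solution of the first equation in (6.1), and define
$$
\xi_n(t)=20\int_{-\infty}^te^{-\lambda_n(t-s)}\xi_0(s)^2\xi_{n-1}(s)\,ds .
$$
By induction, $\sup_{[0,1]}|\xi_n|$ has moments of all orders.

**Lemma 6.2.** *Almost surely, $\sum_n\sup_{[-T,T]}|\xi_n|<\infty$ for every $T$. Nevertheless, $\mathbf E\xi_n^2\to\infty$.*

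*Proof.* With $s_{n+1}=t$, we have
$$
\xi_n(t)=20^n\int_{s_1<\dots<s_n<t}e^{-\sum_j\lambda_j(s_{j+1}-s_j)}\,\xi_0(s_1)^3\xi_0(s_2)^2\cdots\xi_0(s_n)^2\,ds. \tag{6.3}
$$
Since $\lambda_j\ge11$, summing the exponential series gives
$$
\sum_{n\ge1}\sup_{[-T,T]}|\xi_n|\le20e^{22T}\int_{-\infty}^T\exp\Big(-11(T-s)+20\int_s^T\xi_0^2\Big)|\xi_0(s)|^3\,ds .
$$
This is finite by the ergodic theorem, because $20\,\mathbf E\xi_0^2=10<11$.

Now square (6.3) at $t=0$ and apply Wick's formula. The covariance $e^{-|t-s|}/2$ of $\xi_0$ is positive, so restricting all times to $[-1,0]$ gives a lower bound. There each covariance is at least $1/(2e)$, and the number of pairings is $(4n+1)!!\ge(n!)^2$. Hence
$$
\mathbf E\xi_n^2\ge20^{2n}\,\frac{e^{-2\lambda_n}}{(n!)^2}\,\frac{(n!)^2}{(2e)^{2n+1}}=c\,(10/e^2)^{2n}\to\infty. \qquad ∎
$$

For a random variable $X\ge0$ with $\mathbf P(X>\sigma)\le\sigma$, and for any $R>0$, concavity gives
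$$
\mathbf E\varphi(X)\le\varphi(\sigma)+\sigma\varphi(R)+\frac{\varphi(R)}R\,\mathbf EX .
$$
We can therefore fix $\sigma_k\in(0,2^{-k}]$ such that
$$
\mathbf EX\le\lambda_k+1,\quad\mathbf P(X>\sigma_k)\le\sigma_k\quad\Longrightarrow\quad\mathbf E\varphi(X)\le2^{-k}. \tag{6.4}
$$
Put $T_k=1+\log(4/\sigma_k)$.

We now choose the $n_k$ inductively. Set $c_0=1$, $x_0=\xi_0$, and
$$
c_k=\frac{\lambda_k+1}{\sum_{n_{k-1}<n\le n_k}\mathbf E\xi_n^2},\qquad x_n=\sqrt{c_k}\,\xi_n\quad(n_{k-1}<n\le n_k).
$$
By Lemma 6.2, $c_k\to0$ as $n_k\to\infty$, while $\alpha_k\le c_k\sum_n\xi_n^2$. For $n_k$ large enough we thus have $c_k\le c_{k-1}$ and
$$
\mathbf E\alpha_k=\lambda_k+1,\qquad\mathbf P\Big(\sup_{[-T_k,1]}\alpha_k>\sigma_k\Big)\le\sigma_k/2. \tag{6.5}
$$
The process $x$ is stationary in $\ell^2$. It solves the first two lines of (6.1), with constants $\kappa_n\in(0,20]$ determined by the $c_k$.

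### 6.3 A scalar equation

Consider
$$
\dot y=(b-y^2)y+f. \tag{6.6}
$$
Suppose that $b\le S$ and $|f|\le S$ on $[t-1,t]$, for a number $S\ge1$. Where $y^2\ge4S$ we have $\frac d{dt}|y|\le-|y|^3/2$. Every solution on this interval therefore satisfies
$$
y(t)^2\le4S. \tag{6.7}
$$

Call a solution *entire* if it is defined on all of $\mathbb R$. By (6.7) and comparison, there are a largest and a smallest entire solution. They are obtained by starting at time $s$, sending the initial value to $\pm\infty$, and then letting $s\to-\infty$. Both are stationary if $b$ and $f$ are. We denote the largest by $Y[b,f]$.

**Lemma 6.3.** *Let $S\ge1$ be stationary, with $\mathbf E\sup_{[0,1]}S<\infty$. Let $b\le S$ be stationary and integrable, with $\mathbf P(b\le0\text{ on }[0,T])>0$ for every $T$. Put $q=Y[b,0]$.*

1. *One has $\mathbf Eq^2=(\mathbf Eb)_+$.*
2. *Given $\delta>0$, for every sufficiently small $\varepsilon>0$ there is $\delta'>0$ such that, for all stationary $\tilde b,\tilde f$ with $\tilde b\le S$ and $|\tilde f|\le S$,*
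$$
\mathbf E|\tilde b-b|+\mathbf E|\tilde f-\varepsilon|\le\delta'\quad\Longrightarrow\quad\mathbf E\big|Y[\tilde b,\tilde f]^2-q^2\big|\le\delta .
$$

*Proof.* Since $0$ is an entire solution, ergodicity shows that either $q\equiv0$ almost surely or $q>0$ almost surely. In the second case, averaging $\frac d{dt}\log q=b-q^2$ over a long interval gives $\mathbf Eb=\mathbf Eq^2>0$. Conversely, if $\mathbf Eb>0$, then
$$
q(t)^{-2}=2\int_{-\infty}^t\exp\Big(-2\int_s^tb\Big)\,ds<\infty .
$$
This proves part 1.

Next we show that, for $f=\varepsilon\in(0,1]$, there is almost surely only one entire solution. On an interval where $b\le0$, we have $|y|\le2$ after unit time, and $\dot y\ge\varepsilon$ as long as $y\le0$. By ergodicity, such intervals of length $2+2/\varepsilon$ occur arbitrarily far in the past. Positivity is preserved, so every entire solution is positive. For the extremal ones $y_+\ge y_-$,
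$$
\frac d{dt}\log\frac{y_+}{y_-}=-(y_+^2-y_-^2)+\varepsilon\Big(\frac1{y_+}-\frac1{y_-}\Big)\le-(y_+^2-y_-^2).
$$
A monotone stationary process is constant. Hence $y_+=y_-$.

As $\varepsilon\downarrow0$, the process $Y[b,\varepsilon]$ decreases to an entire solution of the unforced equation. This limit is at least $q$, so it equals $q$. By (6.7) and dominated convergence, $\mathbf E|Y[b,\varepsilon]^2-q^2|\le\delta/2$ for all small $\varepsilon$.

Fix such an $\varepsilon$, and let $(b_n,f_n)\to(b,\varepsilon)$ in $L^1(\mathbf P)$, subject to the stated bounds. Along a subsequence, the convergence holds almost surely in $L^1_{\rm loc}(\mathbb R)$. By (6.7) and the equation, the paths $Y[b_n,f_n]$ are then locally bounded and equicontinuous. Every limit point is an entire solution for $(b,\varepsilon)$, so it equals $Y[b,\varepsilon]$. Dominated convergence gives $\mathbf E|Y[b_n,f_n]^2-Y[b,\varepsilon]^2|\to0$ along the subsequence. Since the original sequence was arbitrary, part 2 follows. ∎

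### 6.4 Proof of Theorem 1.4

**Two unforced patterns.** For every $k$ and $T$, the event $\{\alpha_k\le\lambda_k\text{ on }[0,T]\}$ has positive probability. Indeed, the triangular system for $x_0,\dots,x_{n_k}$ tends to zero from any initial condition when $W=0$. By continuity in the noise, the event has positive probability on some later interval of length $T$, and stationarity moves it to $[0,T]$.

Lemma 6.3 thus applies, with $S=1+\alpha_k+|x_0|x_k^2$, to $b=\alpha_k-\lambda_k$. By (6.5),
$$
q_k:=Y[\alpha_k-\lambda_k,0]\quad\text{satisfies}\quad\mathbf Eq_k^2=1. \tag{6.8}
$$
The lemma also applies to $b=\alpha_k-\lambda_k-q_{k+1}^2$. This process has mean zero, so
$$
Y[\alpha_k-\lambda_k-q_{k+1}^2,0]=0. \tag{6.9}
$$

**Choice of the forcing.** Set $\delta_1=1/4$. Given $\delta_k$, choose $\varepsilon_k\le\sigma_k/4$ and then $\delta_k'$ so that Lemma 6.3(2) holds with $\delta=\delta_k$ for both of these choices of $b$. Put $\delta_{k+1}=\delta_k\wedge(\delta_k'/2)$. Finally, choose $\eta_k\in(0,1]$ so small that
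$$
\mathbf E|f_k-\varepsilon_k|\le\delta_k'/2,\qquad\mathbf P\Big(\sup_{[-T_k,1]}|f_k|>\sigma_k/2\Big)\le\sigma_k/2. \tag{6.10}
$$
All parameters in (6.1) are now fixed.

**Truncated solutions.** For $M\ge1$, put $y_k^M=0$ for $k>M$, and define downwards
$$
y_k^M=Y\big[\alpha_k-\lambda_k-(y_{k+1}^M)^2,\ f_k\big],\qquad k=M,\dots,1 .
$$
Let $\pi_k=q_k$ if $M-k$ is even, and $\pi_k=0$ otherwise. By (6.8) and (6.9), $\pi_k=Y[\alpha_k-\lambda_k-\pi_{k+1}^2,0]$. Since $y^M_{M+1}=\pi_{M+1}$, downward induction with Lemma 6.3(2) gives
$$
\mathbf E\big|(y_k^M)^2-\pi_k^2\big|\le\delta_k,\qquad k\le M .
$$
In particular, $\mathbf E(y_k^M)^2\le2$ for all $k$, and
$$
\mathbf E(y_1^M)^2\ge\tfrac34\quad(M\text{ odd}),\qquad\mathbf E(y_1^M)^2\le\tfrac14\quad(M\text{ even}). \tag{6.11}
$$

**Passage to the limit.** By (6.7), each $y_k^M$ and its derivative are locally bounded by random quantities independent of $M$. The laws of $(W,x,y^M)$ are therefore tight in a countable product of copies of $C(\mathbb R)$. Take one weak limit along odd $M$ and one along even $M$.

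Under either limit, the law of $u=(x,y)$ is invariant under time shifts, and every equation in (6.1) holds. The increments of $W$ after time $t$ remain independent of $u$ up to time $t$. The second moment bounds pass to the limit, because (6.7) gives uniform integrability.

It remains to check that $u$ takes values in $H$. By (6.5) and (6.10), with probability at least $1-\sigma_k$ we have $\alpha_k\le\sigma_k$ and $|f_k|\le\sigma_k/2$ on $[-T_k,1]$. On this event (6.7) gives $|y_k(1-T_k)|\le2$, and afterwards $\frac d{dt}|y_k|\le-|y_k|+\sigma_k/2$. By the choice of $T_k$,
$$
\mathbf P\Big(\sup_{[0,1]}|y_k|>\sigma_k\Big)\le\sigma_k. \tag{6.12}
$$
The Borel–Cantelli lemma and shift invariance show that $y$ is continuous in $\ell^2$. Thus $u$ is a mild solution in $H$, and the law of $u_0$ is invariant. By (6.11), the two invariant measures so obtained are different.

**Moments.** By (6.4), (6.5) and (6.12), both $\mathbf E\varphi(\int_0^1\alpha_k)$ and $\mathbf E\varphi(\int_0^1y_k^2)$ are at most $2^{-k}$. Since $\|u\|^2=x_0^2+\sum_k(\alpha_k+y_k^2)$, subadditivity gives
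$$
\mathbf E\,\varphi\Big(\int_0^1\|u_t\|^2\,dt\Big)<\infty \tag{6.13}
$$
for both measures. Their ergodic decompositions therefore contain two distinct ergodic measures $\mu_1,\mu_2$ satisfying (6.13).

By Jensen's inequality, $\mathbf E_{\mu_i}\varphi(\|u_0\|^2)<\infty$, and in particular $\mathbf E_{\mu_i}\|u_0\|<\infty$. The bound (1.5) now follows from (6.2). Both measures have full support, since every point is accessible. Finally, a point at which the asymptotic strong Feller property holds cannot lie in the supports of two distinct ergodic measures [HM06, Theorem 3.16]. ∎

## 7 Examples of tame equations

### 7.1 The hypotheses of Hairer and Mattingly

Let $N$ be a polynomial and assume (1.2), with $V\ge0$. Then $\mathbf E_ze^{2X_0}\le Ce^{(1-\eta)V(z)}$, and the Cauchy–Schwarz inequality gives
$$
\mathbf E_z\,e^{X_0+V(u_1)/2}\le Ce^{V(z)/2}.
$$
Iterating yields $\mathbf E_z\exp(\sum_{k<n}X_k)\le C^ne^{V(z)/2}$. By the Borel–Cantelli lemma, (1.3) holds from every $z$. The bound on the second variation is not needed.

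### 7.2 Polynomial moments

Let $a=0$ and let $N$ be a polynomial of degree $m\ge2$. Gronwall's lemma, applied to $\|J_{s,t}\|$ and to $1+\|u_t\|$, gives
$$
X_0\le C\Big(1+\log\big(1+\|u_0\|+\|W^0\|_\infty\big)+\int_0^1\|u_t\|^{m-1}dt\Big).
$$
The moment condition in Corollary 1.3(3) therefore holds for any invariant measure with a finite moment of order $m-1$. For $m=3$, Theorem 1.4 shows that this order is optimal.

### 7.3 The three-dimensional Navier–Stokes equations at the Lions exponent

On $\mathbb T^3$, let $H$ be the space of mean-zero, divergence-free fields in $H^1$. Take $L=\nu(-\Delta)^{5/4}$, let $-N(u)$ be the Leray projection of $u\cdot\nabla u$, and let the $g_j$ be smooth. Parts 1 and 2 of Assumption A hold with $a=3/5$.

**Proposition 7.1.** *For every $\nu>0$, solutions are global and every point is tame. If Hörmander's condition holds near the origin, there is exactly one invariant probability measure.*

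*Proof.* Write $|\cdot|_s$ for the $H^s$ norm. Sobolev multiplication gives
$$
|u\cdot\nabla\rho|_{-1/4}+|\rho\cdot\nabla u|_{-1/4}\le C|u|_{5/4}|\rho|_1 .
$$
The $H^1$ energy estimate for the linearised equation then yields $\frac d{dt}|\rho|_1^2\le C|u|_{5/4}^2|\rho|_1^2$.

For $k\ge1$, put
$$
I_k=\int_{k-1}^{k+1}|u|_{5/4}^2\,dt,\qquad\omega_k=\sup_{[k-1,k+1]}|W-W_{k-1}| .
$$
On $[k-1,k+1]$, the same estimate applied to $v=u-G(W-W_{k-1})$ gives
$$
\frac d{dt}|v|_1^2\le C\big(1+|u|_{5/4}^2\big)\big(|v|_1^2+\omega_k^2\big). \tag{7.1}
$$

Itô's formula reads
$$
|u_T|_0^2+2\nu\int_0^T|u|_{5/4}^2\,dt=|u_0|_0^2+cT+M_T,
$$
where $M$ is a local martingale with $\langle M\rangle_T\le C\int_0^T|u|_0^2\,dt$. Since $M_T=o(\langle M\rangle_T)+O(1)$, almost surely $\int_0^T|u|_{5/4}^2\,dt=O(1+T)$ throughout the interval of existence. By (7.1), solutions are global.

There is $s\in[k-1,k]$ with $|u_s|_1^2\le CI_k$. Integrating (7.1) from $s$ and using the linearised estimate gives $X_k\le C(1+I_k+\omega_k)$. Hence (1.3) holds.

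When $W=0$, we have $\int_0^\infty|u|_{5/4}^2\,dt<\infty$ and $\frac d{dt}|u|_1^2\le(C|u|_{5/4}^2-c)|u|_1^2$ with $c>0$, so $u_t\to0$. The origin is therefore accessible, and Corollary 1.3(2) applies. ∎

The bound $K_k\le e^{CI_k}$ used here yields moments of the Jacobian only of small order, which is not enough to verify (1.2).
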